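\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\af}{\alpha}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\kp}{\kappa}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\tsr}{{\mathrm{tsr}}}
\newcommand{\GL}{{\mathrm{GL}}}

\title[Cancellation and stable rank one for inclusions]
{Cancellation and stable rank one for inclusions of C*-algebras
of index-finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $1 \in A \subset B$ be an inclusion of C*-algebras of index-finite type,
where $A$ is simple and $\tsr (A) = 1.$
Jeong, Osaka, Phillips, and Teruya showed that $B$ has cancellation,
provided the inclusion has finite depth and $A$ has Property~(SP).
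We give a short direct proof of their theorem.
It needs neither proviso, and it yields the stronger conclusion
\[
\tsr (B) = 1.
\]
In particular, stable rank one passes from a simple unital C*-algebra
to its crossed product by any action of a finite group.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $\sim$ denote Murray-von Neumann equivalence.
A C*-algebra has \emph{cancellation} if $p \oplus r \sim q \oplus r$
implies $p \sim q$ for all projections $p, q, r$ in matrix algebras over it.
A unital C*-algebra of topological stable rank one has this property
(Proposition~6.5.1 of~\cite{Bl1}).

Consider a unital inclusion $1 \in A \subset B$ of index-finite type,
with $A$ simple and $\tsr (A) = 1.$
The main theorem of Jeong, Osaka, Phillips, and Teruya
(Theorem~4.6 of~\cite{JOPT}) states that $B$ has cancellation
if, in addition, the inclusion has finite depth and $A$ has Property~(SP).
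Their proof, the only one we know of, develops the theory of finite depth
for the tower of basic constructions and for cut-downs of the inclusion.
It then uses Izumi's outerness theorem~\cite{Iz} to compare projections,
bounds the stable ranks of corners of an algebra in the tower,
and applies Blackadar's cancellation theorem~\cite{Bl7}.

Our proof uses none of these tools.
It shows, in Theorem~\ref{T:Main}, that $\tsr (B) = 1,$
with no assumption on the depth and without Property~(SP).
Apart from textbook operator algebra theory, we quote only two facts:
stable rank one passes to matrix algebras, and it implies cancellation.

The conclusion $\tsr (B) = 1$ was predicted by Osaka and Teruya
for depth two and Property~(SP),
where they obtained $\tsr (B) \leq 2$
(Theorem~3.2 and Remark~3.7 of~\cite{OT}).
Osaka later proved it when $B$ absorbs the Jiang-Su algebra
(Theorem~2.4 of~\cite{O2}).
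Earlier results for crossed products are discussed in
Remark~\ref{R:Blackadar}.

The central step is to show that, for each full positive $c \in B,$
the invertible elements are dense modulo the left ideal $B c.$
Section~\ref{S:tsr} reduces this to the existence of one full element~$h$
which is suitably small compared with~$c.$
Section~\ref{S:Incl} constructs $h,$
using the embedding of $B$ in $M_n (A)$ given by a quasi-basis.
Section~\ref{S:Canc} completes the proof.

Several ideas are borrowed.
Expanding in a quasi-basis and perturbing the matrix of coefficients
is the method of Theorem~2.2 of~\cite{JOPT}.
The plan of exploiting a stable rank condition on small pieces
underlies both~\cite{Bl7} and~\cite{JOPT}.
The use of nilpotents and zero divisors to produce invertible elements
follows R{\o}rdam~\cite{Ro}.
Other sources are indicated where they are used.

\section{Topological stable rank}\label{S:tsr}

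Let $C$ be a unital C*-algebra, with group of invertible elements $\GL (C).$
The condition $\tsr (C) = 1$ means that $\GL (C)$ is dense in~$C.$
It implies $\tsr (M_n (C)) = 1$ for all~$n$ (Theorem~3.3 of~\cite{Rf}).
It also implies that left invertible elements are invertible:
if $y x = 1$ and $x' \in \GL (C)$ is close to~$x,$
then $y x'$ is invertible, and hence so are $y$ and~$x.$

An element $h \in C$ is \emph{full} if it lies in no proper closed ideal.
Since $C$ is unital, every element of $C$ is then a finite sum
of terms $s h t$ with $s, t \in C.$

We begin with a familiar device; compare Goodearl and Menal~\cite{GM}.

\begin{lem}\label{L:Units}
Let $C$ be a unital C*-algebra with $\tsr (C) = 1,$ and let $k \in C.$
Then $1 + k (a - 1)$ is invertible for a dense set of $a \in C.$
\end{lem}

\begin{proof}
The elements $y$ for which both $y$ and $y + k$ are invertible
form the intersection of two dense open sets, so they are dense.
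Inversion is a homeomorphism of $\GL (C),$
so the corresponding elements $a = 1 + y^{-1}$ are also dense in~$C.$
For these, $1 + k (a - 1) = (y + k) y^{-1}$ is invertible.
\end{proof}

The next lemma is a form of Gaussian elimination.

\begin{lem}\label{L:Elim}
Let $B$ be a unital C*-algebra, and let $c, h \in B$ with $h$ full.
Suppose that
\[
U = \{ s \in B \colon h \in B c s h \}
\]
is dense in~$B.$
Then $\GL (B) + B c$ is dense in~$B.$
\end{lem}

\begin{proof}
Let $S$ be the closure of $\GL (B) + B c.$
Then $\GL (B) S \subset S$ and $S + B c \subset S.$

Let $s \in U$ and $t \in B.$
Write $h = r c s h,$ and put $t' = t - t s r c.$
Then $t' s h = 0,$ so $s h t'$ has square zero, and
\[
1 + s h t = (1 + s h t') + (s h t s r) c \in \GL (B) + B c.
\]
Since $U$ is dense, $1 + s h t \in S$ for all $s, t \in B.$
For $g \in \GL (B)$ and $b \in B$ we deduce that
\[
(g + b c) + s h t = g \big( 1 + (g^{-1} s) h t \big) + b c \in S.
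\]
Taking limits gives $S + s h t \subset S$ for all $s, t \in B.$
As $1 \in S$ and $h$ is full, $S = B.$
\end{proof}

\section{Inclusions of C*-algebras of index-finite type}\label{S:Incl}

Throughout this section, $1 \in A \subset B$ is an inclusion of
\emph{index-finite type}
(Definition~1.2.2 and Lemma~2.1.6 of~\cite{Wa}).
That is, there are a conditional expectation $E \colon B \to A$
and elements $u_1, \ldots, u_n \in B,$ which we call a \emph{quasi-basis},
such that $b = \sum_j u_j E (u_j^* b) = \sum_j E (b u_j) u_j^*$
for all $b \in B.$
We write $B^n$ for the set of columns of length~$n$ over~$B,$
and apply $E$ to matrices entrywise.
If $v \in B^n$ is the column with entries $u_1^*, \ldots, u_n^*,$
the quasi-basis identities read
\begin{equation}\label{E:QB}
b = v^* E (v b) = E (b v^*) v.
\end{equation}
Set $\kp = \| v \|^2,$ and define positive maps
$\ph \colon B \to M_n (A)$ and $T \colon M_n (B) \to A$ by
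\[
\ph (b) = E (v b v^*)
\qquad \mbox{and} \qquad
T (d) = E \big( v^* E (d) v \big).
\]

Parts (1)--(3) of the following lemma are standard (see~\cite{Wa}).
Part~(3) is a version of the Pimsner-Popa inequality~\cite{PP}.

\begin{lem}\label{L:Basic}
With the notation above:
\begin{enumerate}
\item
The column $v$ is left invertible, and $B^n = M_n (A) v.$
\item
The map $\ph$ is an injective *-homomorphism,
and $\ph (b) v = v b$ for $b \in B.$
\item
We have $d \leq \kp^2 E (d)$ for all $m$ and all $d \in M_m (B)_+.$
\item
We have $\| \ph (l) d \ph (l) \| \leq \kp^5 \| l T (d) l \|$
for $l \in A_+$ and $d \in M_n (B)_+.$
\end{enumerate}
\end{lem}

\begin{proof}
By~(\ref{E:QB}), $E (v^*) v = 1$ and $\xi = E (\xi v^*) v$ for $\xi \in B^n.$
This is~(1).
Taking $\xi = v b$ gives $\ph (b) v = v b.$
Hence $\ph$ is injective, and
$\ph (b) \ph (b') = E (\ph (b) v b' v^*) = \ph (b b').$
This proves~(2).

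For $b \in B,$ equation~(\ref{E:QB}) and the Schwarz inequality give
\[
b^* b = E (v b)^* v v^* E (v b)
 \leq \kp E (v b)^* E (v b)
 \leq \kp E (b^* v^* v b)
 \leq \kp^2 E (b^* b).
\]
The same applies to $M_m (A) \subset M_m (B),$
with the quasi-basis $(1_m \otimes u_j)_j$ and the same~$\kp.$
This proves~(3).

For~(4), put $a = E (d)^{1/2} \in M_n (A),$
so that $a \ph (l) = E (a v l v^*).$
Using~(3) at the first and last steps,
\[
\| \ph (l) d \ph (l) \|
 \leq \kp^2 \| a \ph (l) \|^2
 \leq \kp^3 \| a v l \|^2
 = \kp^3 \| l v^* E (d) v l \|
 \leq \kp^5 \| l T (d) l \|.
\qedhere
\]
\end{proof}

The next lemma also follows from Izumi's Theorem~3.3 of~\cite{Iz}.
We give a direct proof.

\begin{lem}\label{L:Ideals}
If $A$ is simple, then each closed ideal $J$ of $B$
equals $B z$ for a central projection $z \in B.$
\end{lem}

\begin{proof}
The set $\Lambda = \{ e \in J_+ \colon \| e \| < 1 \},$ in its natural order,
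is an approximate identity for~$J.$
It is enough to show that this net is Cauchy.
Its limit will be an identity for~$J,$ and so a central projection of~$B.$

Let $t = \sup_{e \in \Lambda} \| E (e) \|$ and let $\ep > 0.$
Choose $e \in \Lambda$ with $\| E (e) \| > t - \ep.$
Then $a = (E (e) - t + \ep)_+$ is nonzero,
and $a E (e) a \geq (t - \ep) a^2.$
By simplicity, there are finitely many $y_i \in A$
with $\sum_i y_i^* a^2 y_i = 1.$
The element $e_0 = \sum_i y_i^* a e a y_i$ belongs to $\Lambda$
and satisfies $E (e_0) \geq t - \ep.$
For every $e_1 \in \Lambda$ with $e_1 \geq e_0,$
Lemma~\ref{L:Basic}(3) now gives
\[
0 \leq e_1 - e_0 \leq \kp^2 E (e_1 - e_0) \leq \kp^2 \ep.
\qedhere
\]
\end{proof}

We now find $k \in A$ such that $\ph (k)$ factors through a given
full element of~$B.$
This takes the place of Lemma~4.4 of~\cite{JOPT}.
The comparison is made in $B^{**},$ where it is easy,
and Lemma~\ref{L:Basic}(4) brings it back to~$B.$
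We use the following facts about projections in a von Neumann algebra
(Section~6.3 of~\cite{KR}).
A finite direct sum of finite projections is finite.
For each projection~$q$ there is a central projection~$z$
such that $z q$ is finite and $q' = (1 - z) q$
satisfies $q' \oplus q' \precsim q'.$

\begin{prp}\label{P:Small}
Suppose that $A$ is simple and infinite dimensional,
and let $c \in B_+$ be full.
Then there are nonzero $h, k \in A,$ a column $y \in B^n,$
and a row $w \in M_{1, n} (B)$ such that
\[
k h = h
\qquad \mbox{and} \qquad
\ph (k) y c w = \ph (k).
\]
\end{prp}

\begin{proof}
Regard $A^{**}$ as a subalgebra of $B^{**},$
and extend $E,$ $\ph,$ and $T$ to normal maps on the second duals.
Then $\ph$ is still a *-homomorphism with $\ph (b) v = v b.$
Let $q \in B^{**}$ be the support projection of~$c.$
Write $1 = \sum_{i = 1}^m s_i c t_i$ with $s_i, t_i \in B.$
The column $(c t_i)_i$ is left invertible,
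and its polar decomposition shows that $1 \precsim q^{\oplus m}.$

An irreducible representation of $A$ is faithful,
so it acts on an infinite dimensional Hilbert space~$H.$
Let $f \in A^{**}$ be the identity of the corresponding summand $L (H).$
Then $f \neq 0$ and $f \oplus f \precsim f.$
The projection $p = \ph (f)$ therefore satisfies
\[
p \oplus p \precsim p \leq 1_n \precsim q^{\oplus m n}.
\]
Take $z \in B^{**}$ and $q' = (1 - z) q$ as above.
Then $z p$ is finite and $z p \oplus z p \precsim z p,$ so $z p = 0.$
Consequently $p \precsim (q')^{\oplus m n} \precsim q' \leq q.$
Thus there is a row $X \in M_{1, n} (B^{**})$
with $q X = X$ and $X^* X = \ph (f).$

Choose a normal state $\om$ on $A^{**}$ with $\om (f) = 1.$
Then
\[
\om \big( T (1_n - X^* X) \big)
 = \om \big( E (v^* v - v^* v f) \big)
 = \om \big( E (v^* v) (1 - f) \big)
 = 0.
\]
By the Kaplansky density theorem,
$X$ is a strong limit of rows over~$B$ of norm at most~$1.$
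Also $c (c + \dt)^{-1} \to q$ strongly as $\dt \to 0^+.$
So $X = q X$ is a strong limit of rows $x = c y^*$
with $y \in B^n$ and $\| x \| \leq 1.$
Since $\om \circ T$ is normal, we can fix such a row for which
the positive contraction
\[
d = 1_n - x^* x = 1_n - y c x \in M_n (B)
\]
satisfies $\om (T (d)) < \kp^{-5} / 2.$

It follows that the spectrum of $T (d) \in A_+$
meets the interval $[0, \, \kp^{-5} / 2).$
Functional calculus on $T (d)$ provides nonzero positive contractions
$h, k, l \in A$ with
\[
k h = h, \qquad k l = k,
\qquad \mbox{and} \qquad \| l T (d) l \| \leq \kp^{-5} / 2.
\]
By Lemma~\ref{L:Basic}(4),
$\| \ph (l) d \|^2 \leq \| \ph (l) d \ph (l) \| \leq 1 / 2,$
so $1_n - \ph (l) d$ is invertible.
Since
\[
\ph (k) y c x = \ph (k) (1_n - d) = \ph (k) (1_n - \ph (l) d),
\]
we may take $w = x (1_n - \ph (l) d)^{-1}.$
\end{proof}

\section{Cancellation for inclusions}\label{S:Canc}

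We keep the notation of Section~\ref{S:Incl},
and now bring in the stable rank of~$A.$

\begin{prp}\label{P:Dense}
Let $1 \in A \subset B$ have index-finite type,
with $A$ simple and infinite dimensional and $\tsr (A) = 1.$
Then $\GL (B) + B c$ is dense in~$B$ for every full $c \in B_+.$
\end{prp}

\begin{proof}
Take $h, k, y, w$ from Proposition~\ref{P:Small}.
Since $A$ is simple and contains~$1,$ the element $h$ is full in~$B.$
By Lemma~\ref{L:Elim}, it suffices to approximate a given $s \in B$
by elements $s'$ with $h \in B c s' h.$

Use Lemma~\ref{L:Basic}(1) to write $y c s = a v$ with $a \in M_n (A).$
As $\tsr (M_n (A)) = 1,$ Lemma~\ref{L:Units} gives $a' \in M_n (A),$
as close to $a$ as we wish, such that
\[
g = 1_n - \ph (k) + \ph (k) a'
\]
is invertible.
Put $s' = s + w (a' - a) v \in B,$ which is then close to~$s.$
From $\ph (k) y c w = \ph (k)$ we get $\ph (k) y c s' = \ph (k) a' v.$
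Moreover $(1_n - \ph (k)) v h = v (h - k h) = 0.$
Hence $g v h = \ph (k) y c s' h,$ and so
\[
h = E (v^*) v h = \big[ E (v^*) g^{-1} \ph (k) y \big] c s' h \in B c s' h.
\qedhere
\]
\end{proof}

We can now prove the main theorem, which contains Theorem~4.6 of~\cite{JOPT}.

\begin{thm}\label{T:Main}
Let $1 \in A \subset B$ be an inclusion of unital C*-algebras
of index-finite type.
If $A$ is simple and $\tsr (A) = 1,$ then $\tsr (B) = 1.$
In particular, $B$ has cancellation.
\end{thm}

\begin{proof}
If $A$ is finite dimensional, so is $B = \sum_j A u_j^*,$
and the result is clear.
Assume therefore that $A$ is infinite dimensional.
Left invertible elements of $B$ are invertible,
since this holds in $M_n (A)$ and $x \mapsto \ph (x) + 1_n - \ph (1)$
is injective, unital, and multiplicative.

Let $b \in B$ and $\ep > 0,$ and put $c_0 = (\ep - | b |)_+.$
By Lemma~\ref{L:Ideals}, the closed ideal generated by $c_0$
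is $B z$ for a central projection~$z.$
Since $c_0 (1 - z) = 0,$ we have $| b | (1 - z) \geq \ep (1 - z).$
So $b (1 - z) + z$ is left invertible, hence invertible.
Thus $b (1 - z)$ is invertible in $B (1 - z).$

The positive element $c = c_0 + 1 - z$ is full.
Proposition~\ref{P:Dense} gives $g \in \GL (B)$ and $r \in B$
with $\| b - g - r c \| < \ep.$
Let $e$ be obtained by applying to $| b |$ a continuous function
$[0, \infty) \to [0, 1]$ which is $0$ on $[0, \ep]$
and $1$ on $[2 \ep, \infty).$
Then $c e z = 0$ and $\| b - b e \| \leq 2 \ep,$ so
\[
\| b z - g e z \| \leq \| b - b e \| + \| (b - g - r c) e z \| < 3 \ep.
\]
For small $\dt > 0,$ the element $g (e + \dt) z + b (1 - z)$
is therefore invertible and within $3 \ep$ of~$b.$
This shows that $\tsr (B) = 1.$
Cancellation follows from Proposition~6.5.1 of~\cite{Bl1}.
\end{proof}

\section{Cancellation for crossed products}\label{S:CrPrd}

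Specializing to finite group actions, we recover and strengthen
Corollary~5.1 of~\cite{JOPT}.

\begin{cor}\label{C:CrPrd}
Let $\af$ be any action of a finite group $G$
on a simple unital C*-algebra $A$ with $\tsr (A) = 1.$
Then $A \rtimes_{\af} G$ has topological stable rank one,
and hence has cancellation.
\end{cor}

\begin{proof}
The canonical unitaries $u_g,$ for $g \in G,$ are a quasi-basis
for the expectation $\sum_g a_g u_g \mapsto a_1$ onto~$A.$
Apply Theorem~\ref{T:Main}.
\end{proof}

\begin{rmk}\label{R:Blackadar}
Corollary~\ref{C:CrPrd} answers the question in Remark~3.3 of~\cite{O1}.
It includes the simple unital case of Blackadar's question
on finite group actions on AF~algebras (Question~8.2.3 of~\cite{Bl3}),
but it says nothing about nonsimple AF~algebras.
Simplicity cannot be omitted from the corollary,
by Example~8.2.1 of~\cite{Bl3}.

The corollary was known under extra hypotheses.
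Fang and Wang~\cite{FW} proved it for separable $A$ with strict comparison
and actions with the weak tracial Rokhlin property.
Osaka~\cite{O2} proved it for separable nuclear $\mathcal{Z}$-stable~$A,$
under restrictions on the traces.
The equivariant $\mathcal{Z}$-stability theorem announced in~\cite{OAI},
combined with Theorem~2.4 of~\cite{O2}, removes those restrictions,
and so also covers simple unital AF~algebras.
None of these results is used here.
\end{rmk}

\end{document}
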